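\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\oo}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}

\title[Arithmetically Cohen--Macaulay manifolds of small codimension]{Arithmetically Cohen--Macaulay manifolds\\ of small codimension in $\PP^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

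\begin{abstract}
We prove Hartshorne's conjecture on complete intersections for arithmetically Cohen--Macaulay manifolds up to a logarithmic factor: such a manifold of codimension $c$ and dimension at least $Cc\log 2c$ is a complete intersection, where $C$ is an absolute constant. If the ideal is generated in a single degree, the bound is linear in $c$.
\end{abstract}

\maketitle

\section{Introduction}
A smooth connected complex projective variety $X\subset\PP^N$ is \emph{arithmetically Cohen--Macaulay} (aCM), or \emph{arithmetically Gorenstein} (aG), when its homogeneous coordinate ring is Cohen--Macaulay, or Gorenstein. Hartshorne \cite{Ha} conjectured that every smooth $X$ with $\dim X>2\codim X$ is a complete intersection. In this range aCM implies aG, by the Barth--Larsen theorem. In codimension $2$ and $3$ the aCM case of the conjecture then follows from structure theorems. A Gorenstein ideal of codimension $2$ is a complete intersection. One of codimension $3$ is Pfaffian \cite{BE}, and defines a singular variety if it needs more than three generators and $N\geq10$. The linkage class of a complete intersection is treated in \cite{HU}.

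From codimension $4$ on there is no comparable description. Reid \cite{Re} determined the shape of the resolution in codimension $4$. Coughlan, Go{\l}{\c e}biowski, G.~Kapustka and M.~Kapustka \cite{CGKK} collected aG Calabi--Yau threefolds in $\PP^7$, partly to guide the search for a structure theorem. Their list and its continuations \cite{SSY}, \cite{KKRSSY} show how varied these manifolds are in low dimension.

Our purpose is to show that this variety disappears in high dimension, in every codimension, and nearly as early as Hartshorne predicted. We prove in Theorem \ref{main} that an aCM manifold of codimension $c$ with $\dim X\geq Cc\log2c$ is a complete intersection. Nothing is assumed about the degree of $X$, or about the number or degrees of its equations. The known criteria in arbitrary codimension bound one of these: the degree \cite{Ha}, \cite{ESS}, \cite{Deg}, the number of equations \cite{Fa}, or their degrees \cite{BEL}, \cite{IR}. For $c\geq4$ we know of no published bound for aCM manifolds that depends on $c$ alone.

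As in \cite{Deg}, we build complete intersections smooth along $X$ one equation at a time. The problem is to show that the differential of the next minimal generator has no zeros on $X$. We study its zero locus in the spirit of the order ideal theorem of Evans and Griffith \cite{EG}. The obstructions lie in the cohomology of higher exterior powers of the conormal bundle, and the short free resolution of $X$ lets us move them into any fixed tensor power. It then suffices to know that the normal bundle is positive, in most directions, at a scale comparable to the degree of the generator. We obtain this from Barth's theorem and from G.~Chen's numerical criterion for the $J$-equation \cite{Ch}. The vanishing theorem we use is a variant of those of Le Potier and Sommese \cite{So}. One step combines duality with Yau's theorem, following Popovici \cite{Po}.

\section{Preliminaries}
Throughout, $X\subsetneq\PP^N$ is smooth and connected of dimension $n$, and $c$ is the \emph{projective dimension} of its coordinate ring over $\C[x_0,\dots,x_N]$. Thus $\codim X\leq c$, with equality exactly when $X$ is aCM. We assume $n\geq3c$. Let $f_1,f_2,\dots$ be minimal generators of the ideal $I_X$, of degrees $a_1\leq a_2\leq\cdots$, and let $V$ be the conormal bundle. The letter $h$ denotes the hyperplane class, the Fubini--Study form, and their pullbacks. Varieties are integral, and $A\ll B$ means that $A/B$ is at most an absolute constant.

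\subsection{Chern roots}
We write $\PP(E)$ for the bundle of lines in $E$, and $\xi_E=c_1(\oo_{\PP(E)}(1))$. The class $\xi_V$ is ample, since $V^*(-1)$ is globally generated. By Barth's theorem \cite{Ba}, $H^{2k}(X,\mathbb Q)=\mathbb Qh^k$ for $k\leq c$. So if $E$ has rank $r\leq c$, the total Chern class of $E^*$ is a product of $r$ factors $1+xh$ with $x\in\C$. We call these numbers the \emph{roots} of $E$, and of its restrictions to linear sections. On $\PP(E)$ they satisfy
\begin{equation}\label{rel}
\prod_x(\xi_E-xh)=0.
\end{equation}
The roots of $V$ are nonzero, because their product is $\deg X$.

\subsection{Complete intersections containing $X$}\label{ci}
Suppose that the sections $df_l\in H^0(V(a_l))$, $l\leq j$, are independent at every point of $X$. For $0\leq l\leq j$ put
\[
B_l=\oo(-a_1)\oplus\dots\oplus\oo(-a_l)\subset V,\qquad V_l=V/B_l,\qquad Q_l=\{f_1=\dots=f_l=0\}.
\]
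Every component of $Q_l$ meets $X$, and $Q_l$ is smooth of codimension $l$ along $X$. Hence $Q_l$ is an integral complete intersection whose singular locus has dimension less than $c$. In particular $X=Q_j$ if $j=\codim X$. The conormal bundle of $X$ in $Q_l$ is $V_l$, and its roots are $a_{l+1},\dots,a_j$ together with those of $V_j$.

If $j<\codim X$, the module $I_X/(f_1,\dots,f_j)$ is generated in degrees $\geq a_{j+1}$ and has projective dimension at most $c$. So $\I=\I_{X/Q_j}$ has a resolution on $\PP^N$
\begin{equation}\label{res}
0\to F_c\to\dots\to F_0\to\I\to0,\qquad F_i\text{ a sum of line bundles }\oo(-b),\ b\geq a_{j+1}.
\end{equation}
It remains exact on a general linear subspace.

\subsection{Intersection numbers}
Let $\eta$ be ample and $h$ nef on a projective variety $Y$ of dimension $m$, and put $s_k=\eta^kh^{m-k}\cdot Y$. The vanishing terms form an initial segment, and the sequence is log-concave by the Khovanskii--Teissier inequalities \cite[\S1.6]{La}. For $\ell\geq1$ we call $Y$ \emph{$(\rho,\ell)$-positive} for $\eta$ if
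\[
s_{k+1}\geq\rho s_k\qquad\text{for }0\leq k\leq m-\ell.
\]
The first lemma is a simple case of Tur\'an's power sum method.

\begin{lem}\label{turan}
Let $E$ have rank at most $c$. Suppose that $\eta=\xi_E+\lambda h$ is ample and that $|x+\lambda|\geq\rho>0$ for all roots $x$ of $E$. Then every subvariety of $\PP(E)$ is $(\rho/4,3c)$-positive for $\eta$.
\end{lem}
\begin{proof}
Multiply $\chi(z)=\prod(1-z/(x+\lambda))$ by the Taylor polynomial of $1/\chi$ of degree $2c-1$. The product has the form $1+\sum_{2c\leq l<3c}b_lz^l$ and is majorised by $(1+z/\rho)^c(1-z/\rho)^{-c}$. Evaluating the majorant at $\rho/2$ gives $\sum|b_l|(\rho/4)^l\leq(3/4)^c<1$. By \eqref{rel}, $s_k+\sum b_ls_{k+l}=0$ for $k\leq m-3c$. If $s_{k+1}<(\rho/4)s_k$, then $s_k>0$ and $s_{k+l}\leq(\rho/4)^ls_k$ by log-concavity, a contradiction.
\end{proof}

\begin{lem}\label{section}
If a $\mathbb Q$-divisor $L$ is big on every subvariety of $\PP(E)$ of dimension at least $d$, then $L$ is ample over a general linear section of codimension $d$.
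\end{lem}
\begin{proof}
If $L|_Y$ is ample plus effective, then $L$ is big on all subvarieties of $Y$ not contained in the effective part. By descending induction there is a closed set $\Sigma$ of dimension less than $d$ such that $L$ is big on all subvarieties not contained in $\Sigma$. The linear section misses the image of $\Sigma$. Over it $L$ is big on every subvariety, hence nef, and then ample by the Nakai--Moishezon criterion.
\end{proof}

\subsection{The $J$-equation}
For $(1,1)$-forms $\Omega>0$ and $\beta\geq0$, let $\tr_\Omega\beta$ be the sum of the eigenvalues of $\beta$ with respect to $\Omega$. It is convex and decreasing in $\Omega$. For a holomorphic map $u$ with $\Omega\geq u^*\omega$ we have $\tr_\Omega u^*\beta\leq\tr_\omega\beta$, since $du$ is a contraction. Consequently, if $u_1,\dots,u_s$ all pull $\beta$ back to the same form $\beta'$, and $k_e>0$, then
\begin{equation}\label{trace}
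\Omega\geq\sum k_eu_e^*\omega\quad\Longrightarrow\quad \tr_\Omega\beta'\leq\frac{\sup\tr_\omega\beta}{\sum k_e}.
\end{equation}
(Apply convexity to the forms $(1-\eps)u_e^*\omega+\eps\Omega/\sum k_e$ and let $\eps\to0$.) The following is the case of a constant function $f\geq0$ in \cite[Thm.~1.11]{Ch}, numbered as in the arXiv version.

\begin{thm}[G.~Chen]\label{chen}
Let $\omega_0,\chi$ be K\"ahler forms on a compact manifold $P$, and let $\kappa,\eps>0$. Suppose that $m\int_Y\omega_0^{m-1}\wedge\chi\leq(\kappa-\eps)\int_Y\omega_0^m$ for every subvariety $Y\subseteq P$ of dimension $m\geq1$. Then there is a K\"ahler form $\omega\in[\omega_0]$ with $\tr_\omega\chi\leq\kappa$.
\end{thm}

\section{The theorem}
Let $g$ be the smaller of $c$ and the number of distinct degrees of minimal generators of $I_X$.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $X\subset\PP^N$ be a smooth connected complex projective variety whose coordinate ring has projective dimension $c$. If
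\[
\dim X\geq C\,c\log 2g,
\]
then $X$ is a complete intersection.
\end{thm}

\begin{cor}\label{cor}
An aCM manifold of codimension $c$ and dimension at least $Cc\log2c$ is a complete intersection. If its ideal is generated in a single degree, then dimension at least $Cc$ suffices.
\end{cor}

Table 1 lists some aCM manifolds cut out by quadrics that are not complete intersections. By the first row, the second bound in Corollary \ref{cor} has the optimal order of growth, and the first is optimal up to the logarithm.

\begin{table}[!ht]
\begin{tabular}{ccc}
\hline
Codim. & Dim. & Description\\
\hline
$c\geq2$ & $c+1$ & $\PP^1\times\PP^c\subset\PP^{2c+1}$\\
3 & 6 & $\Gr(2,5)\subset\PP^9$\\
4 & 6 & quadric section of the cone over $\Gr(2,5)$\\
5 & 10 & spinor variety in $\PP^{15}$\\
\hline
\end{tabular}
\caption{aCM manifolds that are not complete intersections}
\end{table}

Our constant $C$ is very large, so we do not reach the exact range of the conjecture.

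\begin{prob}
Is every aG manifold of codimension $4$ and dimension at least $7$ a complete intersection?
\end{prob}

\section{Positivity}
In this section all bundles have rank at most $c$, are defined on $X$, and are restricted to a fixed smooth linear section, possibly $X$ itself.

\subsection{K\"ahler forms and small roots}

\begin{prop}\label{metric}
Let $D=\dim\PP(E)$, let $\lambda>0$, and let $\ell\geq1$ be an integer. Suppose that $\eta=\xi_E+\lambda h$ is ample and that every subvariety of $\PP(E)$ is $(\rho,\ell)$-positive for $\eta$. Put $\varphi=\ell+D\lambda/\rho$.
\begin{enumerate}
\item There is a K\"ahler form $\omega\in\xi_E+3\lambda h$ with $\omega\geq\lambda h$ and $\tr_\omega(\lambda h)\leq\varphi$.
\item If $D>3c+256\varphi$, then every root of $E$ has modulus greater than $\lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For $Y$ of dimension $m$ put $w_e=\binom me\lambda^es_{m-e}$. Then
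\[
(\eta+\lambda h)^m\cdot Y=\sum w_e,\qquad m\lambda h(\eta+\lambda h)^{m-1}\cdot Y=\sum ew_e.
\]
For $e\geq\ell$ we have $ew_e\leq(D\lambda/\rho)w_{e-1}$, so $\sum ew_e\leq(\varphi-1)\sum w_e$. Apply Theorem \ref{chen} with $\omega_0\in\eta+\lambda h$, $\chi=\lambda h+\omega_0/2D$ and $\kappa=\varphi$, and add $\lambda h$ to the resulting form.

(2) Let $r$ be the rank and $x$ a root with $|x|\leq\lambda$. The product of the other $r-1$ factors of \eqref{rel} is nonzero, since it is nonzero on a fibre. Let $\gamma$ be its $\omega$-harmonic representative. The harmonic form $\omega^r\wedge\gamma$ is cohomologous to $(3+x/\lambda)^r(\lambda h)^r\wedge\gamma$, and therefore
\[
\|\omega^r\wedge\gamma\|^2\leq16^r\|(\lambda h)^r\wedge\gamma\|^2.
\]
As $\gamma$ has degree $2r-2$, the Lefschetz decomposition shows that the left side is at least $r!(D-3r)^r\|\gamma\|^2$. The eigenvalues $\mu_i$ of $\lambda h$ lie in $[0,1]$, so $|(\lambda h)^r|^2\leq r!(\sum\mu_i^2)^r\leq r!\varphi^r$. Finally, $|\beta\wedge\gamma|^2\leq2^{\deg\beta+\deg\gamma}|\beta|^2|\gamma|^2$ for all forms $\beta$, by Cauchy--Schwarz. Together these give $D-3r\leq256\varphi$.
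\end{proof}

\subsection{Cones}
The class $\xi_V$ is ample, but $\xi_{V_l}$ need not be nef. We now bound its negativity. Let $B=\bigoplus_{e=1}^i\oo(-a_e)\subsetneq V$ be a subbundle, let $E=V/B$, and let $Y\subset\PP(E)$ be a subvariety of dimension $m$. The preimage in $V$ of the tautological line is a bundle $U$ on $Y$:
\[
0\to B\to U\to\oo(-\xi_E)\to0.
\]
The variety $\PP(U)$ maps birationally onto a subvariety $\hat Y\subset\PP(V)$, the \emph{cone} over $Y$. Positivity of $\hat Y$ always refers to $\xi_V$. For $0\leq k\leq m$ put $u_k=\xi_V^{k+i}h^{m-k}\cdot\hat Y$ and $v_k=\xi_E^kh^{m-k}\cdot Y$. The formula for the Segre classes of $U$ reads
\begin{equation}\label{segre}
\sum u_kz^k\equiv\frac{\sum v_kz^k}{\prod(1-a_ez)}\pmod{z^{m+1}}.
\end{equation}

\begin{prop}\label{big}
Let $T>0$ exceed $a_1,\dots,a_i$, and let $\Delta\geq1$ satisfy $\sum T/(T-a_e)\leq\Delta$. Suppose that $\hat Y$ is $(T+T/\Delta,\Delta)$-positive and that $m\geq6\Delta$. Then $\xi_E+\lambda h$ is big on $Y$ for $\lambda>8T\Delta/m$.
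\end{prop}
\begin{proof}
A section of $\Sym^qU^*(t)$ is locally a form of degree $q$ in a coordinate $y$ on $U/B$ and coordinates $z_1,\dots,z_i$ along $B$. Order the monomials $z^\alpha$ by degree and then lexicographically. A change of local splitting only adds multiples of $y$ to the $z_e$. So the coefficient of the leading monomial $y^{\alpha_0}z^\alpha$ is a global section of $\alpha_0\xi_E+wh$, where
\[
q=\alpha_0+|\alpha|,\qquad w=t+\sum\alpha_ea_e.
\]
Let $d(\alpha_0,w,\alpha)$ be the dimension of the space of these leading coefficients if $t\geq0$, and zero otherwise. For fixed $q,t\geq0$ these numbers add up to $h^0(\Sym^qU^*(t))$. Differentiation along $\oo(-a_e)\subset U$ sends $\Sym^qU^*(t)$ to $\Sym^{q-1}U^*(t+a_e)$. If $\alpha_e>0$, it lowers $\alpha_e$ by one and multiplies the leading coefficient by $\alpha_e$. Hence $d$ is non-increasing in each of $\alpha_1,\dots,\alpha_i$.

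Give the triples $(\alpha_0,w,\alpha)$ the probability measure proportional to $d\cdot\exp(-\eps(Tq+t))$, and write $\langle\cdot\rangle$ for the mean. We have $Tq+t=T\alpha_0+w+\sum(T-a_e)\alpha_e$. Comparison with a geometric distribution gives $\langle\eps\alpha_e\rangle\leq1/(T-a_e)$, so
\begin{equation}\label{mean}
\langle\eps T|\alpha|\rangle\leq\Delta.
\end{equation}
Since $\xi_V$ and $h$ are nef on $\PP(U)$, Riemann--Roch and Fujita vanishing \cite[\S1.4]{La} give
\[
h^0(\Sym^qU^*(t))=\sum_ku_k\frac{q^{k+i}\,t^{m-k}}{(k+i)!\,(m-k)!}+O\bigl((1+q+t)^{m+i-1}\bigr).
\]
Let $\bar k$ be the mean of $k$ for the weights $u_kT^{-k}$. As $\eps\to0$ we obtain $\langle\eps Tq\rangle\to\bar k+i+1$ and $\langle\eps t\rangle\to m-\bar k+1$. These weights grow by a factor at least $1+1/\Delta$ at each $k\leq m-\Delta$, so $m-\bar k\leq2\Delta$. With \eqref{mean} this yields
\[
\liminf\langle\eps T\alpha_0\rangle\geq m-3\Delta\geq m/2,\qquad\limsup\langle\eps w\rangle\leq4\Delta.
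\]
Suppose that $\xi_E+\lambda h$ is not big. Since $\xi_E+Kh$ is ample for large $K$, we then have $w\geq\lambda\alpha_0$ whenever $d\neq0$. Taking means gives $\lambda\leq8T\Delta/m$.
\end{proof}

The next result verifies the hypothesis on $\hat Y$ from the roots alone.

\begin{prop}\label{cone}
There is an absolute constant $C_1\geq8$ with the following property. Let $T>0$ exceed $a_1,\dots,a_i$. Suppose that each root of $E$ is either real and greater than $T$, or of modulus at least $4T$. Suppose also that
\begin{equation}\label{Delta}
\sum_{x\text{ root of }V}\frac{\max(T,|x|)}{\bigl|T-|x|\bigr|}\leq\Delta.
\end{equation}
Then every cone $\hat Y$ is $(T+T/8\Delta,\,C_1\Delta)$-positive.
\end{prop}
\begin{proof}
Put $\delta=1/8\Delta$, and suppose that $u_{k_1+1}<(1+\delta)Tu_{k_1}$ for some $k_1\leq m-C_1\Delta$. Put $T'=(1+\delta)^2T$. Divide $u_k$ and $v_k$ by $T'^k$, and then by a constant so that $\max u_k=1$. By log-concavity the maximum is attained at some $k_0\leq k_1$, and $u_k\leq(1+\delta)^{k_1-k}$ for $k_1\leq k\leq m$.

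Let $b$ run over the numbers $a_e/T'$, and $p$ over the numbers $T'/x$ for the roots $x$ of $E$. Each $p$ lies in $(0,1)$ or satisfies $|p|\leq1/3$, and
\begin{equation}\label{sum}
\sum\frac1{1-b}+\sum\frac1{1-|p|}\leq2\Delta.
\end{equation}
Extend $v_k$ to all $k\geq0$ by the recurrence coming from \eqref{rel}. Then $v(z)=\sum v_kz^k$ is rational with denominator $\prod(z-p)$, and $v(\infty)=0$. Put $\chi(z)=\prod(1-bz)$ and extend $u_k$ by $\sum u_kz^k=v/\chi$, in agreement with \eqref{segre}. Let
\[
k_2=k_1+\lfloor C_1\Delta/2\rfloor,\qquad\eps=(1+\delta)^{k_1-k_2},\qquad F(z)=\sum_{k\geq0}u_{k_2+k}z^k.
\]
The function $F$ has denominator $\chi\prod(z-p)$ and vanishes at infinity.

We first bound $F$. Consider the Blaschke products
\[
\beta=\prod\frac{z-p}{1-\bar pz},\qquad\Theta=\beta\prod\frac{z-b}{1-bz},
\]
and put $G=\beta F=\sum G_kz^k$. By \eqref{sum}, $G$ is holomorphic on $|z|\leq1+\delta$, and there $|\Theta|\leq\exp(4\delta\cdot2\Delta)<3$. The quotient $G/\Theta$ is holomorphic on $|z|\geq1$, including infinity. Comparing its quadratic means on the circles of radius $1$ and $1+\delta$ gives
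\[
\sum|G_k|^2(1+\delta)^{2k}\leq9\sum|G_k|^2.
\]
So the terms with $k<3/\delta$ make up at least half of $\sum|G_k|^2$. These terms depend only on the $u_{k_2+k}$ with $k<3/\delta$, and $k_2+3/\delta\leq m$ for large $C_1$. Since $|\beta|=1$ on the unit circle,
\[
\sum|G_k|^2\leq2\sum_{k<3/\delta}u_{k_2+k}^2\ll\eps^2\Delta.
\]
By Cauchy--Schwarz and the last two displays, $|G(z)|\ll\eps\Delta$ for $|z|\leq1$.

Let $\Gamma$ be the boundary of the convex hull of $\{|z|\leq1/2\}\cup\{1\}$. It encloses $0$ and all the $p$, so $\oint_\Gamma vz^{-k-1}dz=0$ for $k\geq0$. Substituting $v=\chi\sum_{l<k_2}u_lz^l+\chi z^{k_2}F$, we obtain
\[
v_k=-\frac1{2\pi\sqrt{-1}}\oint_\Gamma\chi(z)\,z^{k_2-k-1}\frac{G(z)}{\beta(z)}\,dz\qquad(0\leq k\leq k_1).
\]
On $\Gamma$ we have $|1-z|\leq3(1-|z|)$ and $|z-p|\geq(1-|p|)/6$. From \eqref{sum} and the identity $|1-\bar pz|^2=|z-p|^2+(1-|z|^2)(1-|p|^2)$ it follows that
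\[
|\chi(z)|\leq\chi(1)\exp\bigl(6\Delta(1-|z|)\bigr),\qquad|\beta(z)|^{-1}\leq\exp\bigl(144\Delta(1-|z|)\bigr).
\]
For large $C_1$ we also have $|z|^{k_2-k-1}\leq\exp(-151\Delta(1-|z|))$. Hence
\[
|v_k|\ll\chi(1)\,\eps\Delta\int_\Gamma\exp\bigl(-\Delta(1-|z|)\bigr)|dz|\ll\chi(1)\,\eps\qquad(k\leq k_1).
\]
The Taylor coefficients of $1/\chi$ are nonnegative with sum $1/\chi(1)$, so $1=u_{k_0}\ll\eps$. This is impossible for large $C_1$.
\end{proof}

\section{Vanishing}\label{van}
We keep the notation of Section \ref{ci}, with $j<\codim X$, and restrict everything to a general linear subspace $\PP'$ of codimension at least $c$. Then $X'=X\cap\PP'$ and all the $Q_l$ are smooth. Throughout this section we assume that we are given $E=V_{j'}$ with $j'\leq j$, a rational number $\sigma>0$, and a K\"ahler form $\omega$ on $\PP(E)$ such that
\begin{equation}\label{hyp}
\omega\in\xi_E+\sigma h,\qquad\tr_\omega(\sigma h)\leq\varphi,\qquad a_l\geq\sigma\ \text{ for }j'<l\leq j.
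\end{equation}

\subsection{Tensor products}
A \emph{test datum} of type $(m,\kappa,\tau)$ consists of
\begin{itemize}
\item a holomorphic map $Y\to X'$ from a complex manifold of pure dimension $m$, with at most countably many components;
\item a complete K\"ahler form $\Omega$ on $Y$, bounded below by a positive multiple of $h$;
\item a Hermitian line bundle $M$ on $Y$ with Chern form $\Omega-\eta-\tau h$, where $\eta\geq0$ and $\tr_\Omega\eta\leq\kappa$.
\end{itemize}
For a vector bundle $G$ on $X'$, let $\HH^i(G)$ be the cohomology of the complex of $(0,\bullet)$-forms $y$ on $Y$ with values in $G\otimes M^{-1}$ such that $y$ and $\db y$ are in $L^2$. Smooth forms on $X'$ pull back to bounded forms. Using smooth splittings we see that this complex is exact in $G$. So $\HH^\bullet$ extends to a cohomological functor on $D^b(X')$.

\begin{prop}\label{lepotier}
Let $W=\bigotimes_{e=1}^s\Lambda^{k_e}V_j$, with $s\geq0$ and all $k_e\geq1$. Then
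\[
\HH^i(W(t))=0\qquad\text{if }\ t+\tau\leq s\sigma\ \text{ and }\ i+2sc<m-\kappa-2\varphi.
\]
\end{prop}
\begin{proof}
The bundle $\Lambda^kV_j$ has a left resolution of length at most $c$ by the bundles $\Sym^l(B_j/B_{j'})\otimes\Lambda^{k-l}E$. By the last condition in \eqref{hyp}, it suffices to treat $W=\bigotimes\Lambda^{k_e}E$ in the range $i+sc<m-\kappa-2\varphi$.

Let $r$ be the rank of $E$, and assume $k_e\leq r$. Let $\pi\colon P\to X'$ be the $s$-fold fibre product of $\PP(E)$. Put $f=s(r-1)$, $p=\sum(r-k_e)$ and $L=\oo(-k_1,\dots,-k_s)$. On $\PP^{r-1}$ the bundle $\Omega^q(-k)$ is acyclic for $q<r-k$, and has only top cohomology for $q=r-k$. Filtering $\Omega_P^p$ by base degree therefore gives $R\pi_*(\Omega^p_P\otimes L)=W[-f]$.

Represent the identity of $W$ by a smooth $\db$-closed $(p,f)$-form $\Psi$ on $P$ with values in $\pi^*W^*\otimes L$. The map of complexes $y\mapsto\Psi\wedge\pi^*y$ has a left inverse: apply the natural map $\Omega_P^p\otimes L\to K_{P/X'}\otimes\pi^*W$ and integrate over the fibres. Both operations pull back to $P_Y=P\times_{X'}Y$, which we equip with the complete K\"ahler form
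\[
\tilde\Omega=\Omega+\sum k_e\omega_e+(s\sigma-t-\tau)h.
\]
Here $\omega_e$ is $\omega$ on the $e$-th factor. In finitely many local trivialisations of $\pi$ this metric is uniformly equivalent to a product, so both operations are bounded in $L^2$. It remains to show that the $L^2$ cohomology of $L(t)\otimes M^{-1}$ vanishes in bidegree $(p,i+f)$.

This line bundle has Chern form $\beta-\tilde\Omega$, where $\beta=\eta+(s+\sum k_e)\sigma h\geq0$. By \eqref{trace}, $\tr_{\tilde\Omega}\beta\leq\kappa+2\varphi$. The curvature term of the Bochner--Kodaira--Nakano identity is thus at least
\[
(m+f)-p-(i+f)-\tr_{\tilde\Omega}\beta\geq m-i-sc-\kappa-2\varphi>0.
\]
On a complete K\"ahler manifold such a uniform bound gives the vanishing \cite[Ch.~VIII, \S4]{De}.
\end{proof}

\subsection{Using the resolution}
The resolution \eqref{res} lets us raise the twist from $\sigma$ to any fixed multiple of $\sigma$, as long as we do not pass the next generator.

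\begin{prop}\label{chain}
Let $S\geq1$ be an integer and $0<a\leq\min(a_{j+1},S\sigma)$. Suppose that $m-\kappa-2\varphi>20S^2c$. Then for $i\leq c$ we have
\begin{align*}
\HH^i(V_j(t))&=0&&\text{if }t+\tau\leq a-\sigma/2,\\
\HH^i(\Lambda^kV_j(t))&=0&&\text{if }t+\tau\leq a+\sigma/2\text{ and }k\geq2.
\end{align*}
\end{prop}
\begin{proof}
Put $J_l=\I\otimes^{\mathbf L}_{\oo_{Q_l}}\oo_{X'}$ for $0\leq l\leq j$. The cohomology sheaves of $J_j$ are the $\Lambda^kV_j$ in degree $1-k$, for $k\geq1$. The divisor $Q_l\subset Q_{l-1}$ gives an exact triangle
\begin{equation}\label{tri}
J_l(-a_l)[1]\to J_{l-1}\to J_l\to J_l(-a_l)[2].
\end{equation}
So each $J_l$ is an iterated extension of objects $\Lambda^kV_j(-b)[e]$ with $k\geq1$, $b\geq0$ and $0\leq e\leq c$.

Fix $1\leq s\leq S$ and a tensor product $W_1$ of $s-1$ positive exterior powers of $V_j$. Put $u=t+\tau-(s-1)\sigma$ and $A_l(i,u)=\HH^i(W_1\otimes J_l(t))$. Then $A_l(i,u)=0$ for $i<-c$. For $i\leq15S^2c$, Proposition \ref{lepotier} and \eqref{res} give
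\begin{equation}\label{start}
A_l(i,u)=0\ \text{ if }u\leq0,\qquad A_0(i,u)=0\ \text{ if }u\leq a.
\end{equation}
Let $\eps=\sigma/8Sc$. We claim that
\begin{equation}\label{claim}
A_l(i,u)=0\qquad\text{if }i\leq15S^2c\ \text{ and }\ u+\eps(i+c+l)\leq a.
\end{equation}
We may assume $i\geq-c$. For $l=0$ the claim follows from \eqref{start}, and we induct on $l$. If $a_l\leq2\eps$, the triangle \eqref{tri} gives an exact sequence
\[
A_l(i-2,u+a_l)\to A_l(i,u)\to A_{l-1}(i-1,u+a_l).
\]
Both outer terms are in the range of \eqref{claim}, so we conclude by ascending induction on $i$. If $a_l>2\eps$, we use instead
\[
A_{l-1}(i,u)\to A_l(i,u)\to A_l(i+2,u-a_l).
\]
By \eqref{start} we may assume $u>0$, and then $i<a/\eps\leq8S^2c$. So again both outer terms are in the range, and we conclude by ascending induction on $\lceil u\rceil$. This proves \eqref{claim}. In particular
\begin{equation}\label{Jj}
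A_j(i,u)=0\qquad\text{for }i\leq Sc,\ u\leq a-\sigma/2.
\end{equation}

Now let $W$ be a tensor product of $s$ positive exterior powers of $V_j$, with $1\leq s\leq S+1$. We show by descending induction on $s$ that $\HH^i(W(t))=0$ for $i\leq sc$, provided that $t+\tau\leq a-\sigma/2$ if $s=1$, and $t+\tau\leq a+\sigma/2$ if $s\geq2$. For $s=S+1$ this follows from Proposition \ref{lepotier}.

For $k\geq2$ the bundle $\Lambda^kV_j$ is a direct summand of $V_j\otimes\Lambda^{k-1}V_j$. So in the inductive step we may assume $W=W_1\otimes V_j$. The cokernel of $\HH^i(W_1\otimes J_j(t))\to\HH^i(W(t))$ is filtered by subquotients of the groups $\HH^{i+k}(W_1\otimes\Lambda^kV_j(t))$ with $2\leq k\leq c$. These vanish by the case $s+1$, and the source vanishes by \eqref{Jj}. The cases $s=1,2$ give the proposition.
\end{proof}

\subsection{Generators of small degree}

\begin{prop}\label{nozero}
If $a_{j+1}\leq S\sigma$ and $\dim X'-c-2\varphi>20S^2c$, then the section $df_{j+1}$ of $V_j(a_{j+1})$ has no zeros on $X'$.
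\end{prop}
\begin{proof}
Write $a=a_{j+1}$ and $f=f_{j+1}\in H^0(\I(a))$. Suppose that $Z$ is an irreducible component of the zero set. It has codimension at most $c$ in $X'$, and codimension $e\leq2c$ in $Q_j$. Choose a resolution $\nu\colon\tilde Z\to Z$ and an effective $\mathbb Q$-divisor $D$ on $\tilde Z$ with simple normal crossing support such that $h-D$ is ample.

Take a rational $0<\tau\leq\sigma/2$ with $\lfloor\tau D\rfloor=0$, and a smooth Kawamata cover $\pi\colon Y\to\tilde Z$ on which $\pi^*(\tau D)$ is integral \cite[\S4.1]{La}. Then $M=\oo(-\pi^*(\tau D))$ and a K\"ahler form in $\tau\pi^*(h-D)$ give a test datum of type $(\dim Z,0,\tau)$. The trace splits $\oo_{\tilde Z}\to\pi_*M^{-1}$. So Proposition \ref{chain} gives $H^{k-1}(\tilde Z,\Lambda^kV_j(a))=0$ for $k\geq2$, and hence
\[
H^0(\tilde Z,L\nu^*\I(a))\to H^0(\tilde Z,V_j(a))
\]
is injective. Here the derived pullback is taken from $Q_j$. The image of $f$ on the right is $df=0$, so its image on the left is zero too.

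The cycle class of $Z$ factors as $\oo_{Q_j}\to R\nu_*\oo_{\tilde Z}\to\Omega^e_{Q_j}[e]$. By the Lefschetz theorem it is a nonzero multiple of $h^e$. The projection formula now gives
\[
f\cdot h^e=0\quad\text{in }H^e(\I(a)\otimes\Omega^e_{Q_j}).
\]

We show that this is impossible. By \eqref{res}, $H^i(\I(t))=0$ for $t<a$ and $i\leq2e$. Multiplication by $h^e$ is the composite of the connecting maps of the sequences $0\to\Omega^p_{\PP'}\to\bigoplus\oo(-p)\to\Omega^{p-1}_{\PP'}\to0$, so $f\cdot h^e\neq0$ in $H^e(\I(a)\otimes\Omega^e_{\PP'})$. The same sequences give $H^i(\I(t)\otimes\Omega_{\PP'}^p)=0$ for $t<a$ and $i\leq2e$. Finally, $\Omega^e_{Q_j}$ has a left resolution by the bundles $\Sym^k(\bigoplus_{l\leq j}\oo(-a_l))\otimes\Omega_{\PP'}^{e-k}|_{Q_j}$. Hence $H^e(\I(a)\otimes\Omega^e_{\PP'})$ injects into $H^e(\I(a)\otimes\Omega^e_{Q_j})$, a contradiction.
\end{proof}

\subsection{Generators of large degree}

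\begin{prop}\label{nosub}
Suppose that $a:=S\sigma\leq a_{j+1}$. Let $Z$ be a projective variety of dimension $m$ with a map to $X'$ such that $h^m\cdot Z>0$, and assume that $3m/4-2\varphi>20S^2c$. Let $L$ be a line bundle on $Z$ such that $V_j\otimes L$ has a nonzero section $\zeta$, and let $\lambda\geq0$ be such that $L+\lambda h$ is nef. Then
\[
(L+\lambda h)h^{m-1}\cdot Z\geq\frac a{16}\,h^m\cdot Z.
\]
\end{prop}
\begin{proof}
Suppose not. We may assume that $Z$ is smooth. Fix an ample divisor $H$, a small rational $\eps>0$, and K\"ahler forms $\alpha\in\frac a2h+\eps H$ and $\eta\in L+\lambda h+\eps H$. With $K=m/8$ we then have $m\int\eta\wedge\alpha^{m-1}\leq K\int\alpha^m$. The bundle $M=L^{-1}$ has a smooth metric with Chern form $\alpha-\eta-\tau h$, where $\tau=a/2-\lambda\leq a-\sigma/2$.

\emph{A singular metric.} Let $\mathcal C$ be the weak closure, among currents, of the convex set of smooth positive $(1,1)$-forms $\gamma$ with $\tr_\gamma\eta\leq K$. We claim that $\mathcal C$ meets the compact convex set $\mathcal A$ of closed positive currents in $[\alpha]$. (Finer results on such currents are in \cite{Li}.) Otherwise the Hahn--Banach theorem gives a smooth real $(m-1,m-1)$-form $G$ with
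\[
\sup_{\Theta\in\mathcal A}\int\Theta\wedge G<\inf_{\gamma\in\mathcal C}\int\gamma\wedge G.
\]
Since $\mathcal C$ is stable under adding positive forms, $G\geq0$, and after a small perturbation $G>0$. Let $\mu$ be the pointwise minimum of $\gamma\wedge G$ subject to $\tr_\gamma\eta\leq K$. In an $\eta$-unitary frame the minimiser is a multiple of the matrix $G^{-1/2}$. So $\mu$ is a smooth volume form, and the infimum above equals $\int\mu$.

By Yau's theorem \cite{Ya} there is a K\"ahler form $\Theta\in\mathcal A$ with $\Theta^m$ a constant multiple of $\mu$. Pointwise we have $(\tr_\Theta\eta)\,\Theta\wedge G\geq K\mu$, so Cauchy--Schwarz gives
\[
\int\Theta\wedge G\cdot\int(\tr_\Theta\eta)\,\Theta^m\geq K\int\mu\cdot\int\alpha^m.
\]
The second factor on the left is $m\int\eta\wedge\alpha^{m-1}\leq K\int\alpha^m$. Hence $\int\Theta\wedge G\geq\int\mu$, a contradiction. We obtain $\alpha+dd^c\psi\in\mathcal C$ with $\psi\leq-1$.

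\emph{Test data.} Choose a divisor $\Sigma$ such that $Z^\circ=Z\setminus\Sigma$ is affine and \'etale over $\C^m$, and such that $\alpha=dd^cp$ on $Z^\circ$ for a smooth function $p$. Let $\varrho$ be a smooth plurisubharmonic exhaustion of $Z^\circ$, and let $Y=\{\varrho<R\}$. Small translations are defined near $\bar Y$. Convolving $\psi+p$ with a radial kernel of radius $\delta$ and subtracting $p$ gives smooth functions $\psi_\delta$ that decrease to $\psi$. By convexity of the trace, for small $\delta$ the form
\[
\Omega=\alpha+dd^c\tilde\psi_\delta,\qquad\tilde\psi_\delta=\psi_\delta-\delta\log(R-\varrho),
\]
is a complete K\"ahler form on $Y$ with $\tr_\Omega\eta\leq m/4$. In particular $\Omega\geq4\eta/m$. Multiplying the metric of $M$ by $\exp(-\tilde\psi_\delta)$, we obtain a test datum of type $(m,m/4,\tau)$.

Any countable disjoint union of these is again a test datum, and on it $\HH^0(V_j)=\HH^1(V_j)=0$ by Proposition \ref{chain}. By the closed graph theorem, $\db$ on sections then has a bounded inverse. Hence there is a constant $C_2$, independent of $R$ and $\delta$, such that
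\begin{equation}\label{apriori}
\|\theta\zeta\|\leq C_2\|\db(\theta\zeta)\|
\end{equation}
for every smooth function $\theta$ with compact support in $Y$.

\emph{Cutting off.} Let $\upsilon\leq0$ be the logarithm of the norm of an equation of $\Sigma$. Let $\theta=\theta_0(\upsilon/A)$, where $\theta_0$ equals $1$ on $[-1,0]$ and $0$ on $(-\infty,-2]$. For each $A$, choose $R$ so that $Y$ contains the support of $\theta$, and let $\delta\to0$. The left side of \eqref{apriori} stays above a positive constant that is independent of $A$ for large $A$. The square of the right side is at most a constant times
\[
\int e^{\psi_\delta}\,d\theta\wedge d^c\theta\wedge(2\alpha+dd^c\psi_\delta)^k,\qquad k=m-1.
\]
For small $\delta$ we have $\psi_\delta\leq0$ near the support of $\theta$, and so $e^{\psi_\delta/k}(2\alpha+dd^c\psi_\delta)\leq2\alpha+k\,dd^ce^{\psi_\delta/k}$. By the monotone convergence theorem of Bedford and Taylor \cite{BT}, the upper limit of the integral is at most $\int d\theta\wedge d^c\theta\wedge\Phi$. Here $\Phi=(2\alpha+k\,dd^ce^{\psi/k})^k$ is a closed positive current on all of $Z$.

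Choose a smooth convex function $F$ that is constant on $(-\infty,-3]$ and has $F''\geq\theta_0'^{\,2}$. Expanding $\int dd^cF(\upsilon/A)\wedge\Phi=0$, and using that $dd^c\upsilon$ is bounded on $Z^\circ$, we find
\[
\int d\theta\wedge d^c\theta\wedge\Phi\leq-\frac1A\int F'(\upsilon/A)\,dd^c\upsilon\wedge\Phi=O(1/A).
\]
For large $A$ this contradicts \eqref{apriori}.
\end{proof}

\section{The proof of Theorem \ref{main}}
Fix the absolute constants $\delta=10^{-5}$, $\eps=10^{-8}$ and $S=3/(\delta\eps)$, and put $\ell=\lceil\delta n\rceil$ and $d=\lceil n/4\rceil$. Assume that $n\geq Cc\log2g$, with $C$ large in terms of $C_1$ and these constants. In particular $\ell/2>20S^2c$.

Let $j\geq0$ be maximal such that $df_1,\dots,df_j$ are independent at every point of $X$. By Section \ref{ci} it suffices to show that $j=\codim X$. Suppose not, and let $\rho>0$ be the smallest modulus of a root of $V_j$. We shall show that all roots of $V_j$ have modulus greater than $\rho$.

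\subsection*{Step 1: a K\"ahler form at the scale $\rho$}
The degrees $a_1,\dots,a_j$ take at most $g$ values. So the numbers $T\in[\rho/8,\rho/4]$ at distance at least $\rho/32g$ from all of them form a set of measure at least $\rho/16$. The average of each $T/|T-a_l|$ over this set is $\ll\log2g$. We can therefore choose $T\in[\rho/8,\rho/4]$ so that \eqref{Delta} holds with
\[
\Delta\ll c\log2g.
\]
Let $E=V_{j'}$, where $j'$ is the number of $l\leq j$ with $a_l<T$. Choose a rational $\lambda\in[\eps T,2\eps T]$. By Proposition \ref{cone}, and Proposition \ref{big} with $C_1\Delta$ in place of $\Delta$, the class $\xi_E+\lambda h$ is big on all subvarieties of $\PP(E)$ of dimension at least $d$. By Lemma \ref{section} it is ample over a general linear section $X'$ of codimension $d$.

The roots of $E$ satisfy $|x+\lambda|\geq T/2$. By Lemma \ref{turan}, all subvarieties over $X'$ are $(T/8,3c)$-positive. Since $\dim\PP(E|_{X'})\leq n$, Proposition \ref{metric}(1) gives \eqref{hyp} with
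\[
\sigma=3\lambda\geq3\eps\rho/8,\qquad\varphi=9c+48\eps n\leq\ell/8.
\]
So the results of Section \ref{van} apply on $X'$.

\subsection*{Step 2: the next generator has large degree}
By maximality of $j$, the section $df_{j+1}$ of $V_j(a_{j+1})$ vanishes somewhere on $X$. Its zero set has codimension at most $c$, so it meets $X'$. Proposition \ref{nozero} gives $a_{j+1}>a:=S\sigma$. We deduce the following.

\smallskip
\noindent$(*)$ \emph{Let $l\leq j$, and let $Y\subset\PP(V_l|_{X'})$ be a subvariety not contained in $\PP(B_j/B_l)$. If $\lambda'\geq0$ is rational and $\eta=\xi_{V_l}+\lambda'h$ is ample on $Y$, then $Y$ is $(a/16,\ell)$-positive for $\eta$.}
\smallskip

Indeed, let $m=\dim Y$. We may assume that $m\geq\ell$ and $s_{m-\ell}>0$. Cut $Y$ by $m-\ell$ general divisors in a very ample multiple of $\eta$. On the resulting variety $Z$ the tautological map $\oo(-1)\to V_j$ is nonzero. Proposition \ref{nosub} gives $s_{m-\ell+1}\geq(a/16)s_{m-\ell}$, and $(*)$ follows by log-concavity.

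\subsection*{Step 3: a K\"ahler form at a larger scale}
Put $T'=a/32$ and $\lambda'=50\delta T'$. Let $E'=V_{j''}$, where $j''$ is the number of $l\leq j$ with $a_l\leq T'/2$. Let $P_0=\PP(B_j/B_{j''})\subset\PP(E')$, which may be empty. The class $\xi_{E'}-(T'/2)h$ is ample on $P_0$.

Let $Y\subset\PP(E'|_{X'})$ have dimension at least $d$. If $Y\not\subset P_0$, then the cone $\hat Y$ is not contained in $\PP(B_j)$, so it is $(2T',\ell)$-positive by $(*)$. We have $\sum_{l\leq j''}T'/(T'-a_l)\leq2c\leq\ell$ and $\lambda'>8T'\ell/d$. Proposition \ref{big}, with $\Delta=\ell$, shows that $\eta=\xi_{E'}+\lambda'h$ is big on $Y$. This is also true if $Y\subset P_0$. By Lemma \ref{section}, $\eta$ is ample over a general linear section $X''\subset X'$ of codimension $d$.

Every subvariety of $\PP(E'|_{X''})$ is $(T'/2,\ell)$-positive for $\eta$. This is clear for those contained in $P_0$, and follows from $(*)$ for the others. The dimension $D$ of $\PP(E'|_{X''})$ lies between $n/3$ and $n$, and
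\[
3c+256\,(\ell+2D\lambda'/T')\leq3c+256\cdot102\,\delta n<n/3.
\]
By Proposition \ref{metric}(2), every root of $E'$ has modulus greater than
\[
\lambda'\geq\delta S\sigma\geq9\rho/8.
\]
The roots of $V_j$ are among those of $E'$, so this contradicts the definition of $\rho$. \qed

\begin{rem}
The logarithm enters only through the choice of $T$ in Step 1, where the degrees of the generators already found may be spread densely over $[\rho/8,\rho/4]$. All other steps need only $n\geq Cc$.
\end{rem}

\begin{prob}
Does Theorem \ref{main} hold without the factor $\log2g$?
\end{prob}

\end{document}
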